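\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{rem}[df]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Trd}{Trd}

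\title[Classification of minimal representations of $p$-adic groups]{Classification of minimal representations of simple $p$-adic groups of higher rank and of their covering groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the irreducible smooth representations attached to the minimal nilpotent orbit for all simply connected, absolutely almost simple $p$-adic groups of relative rank at least two and all their finite central extensions. They are unitarizable unless the group is $\SL(n,F)$. The list includes a representation of the double cover of the non-split $\Spin(7)$, which we construct. The proof rests on a theorem about arbitrary irreducible representations: outside the relative types $C$ and $BC$, the isomorphism class and the unitarizability are determined by the Fourier--Jacobi module together with the action of at most two root subgroups.\\
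\textit{Mathematics Subject Classification:} 22E50, 11F27.\\
\textit{Key Words and Phrases:} Minimal representation; $p$-adic group; Covering group; Fourier--Jacobi module.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a finite extension of $\mathbb{Q}_p$, and $G$ the group of $F$-points of a simply connected, absolutely almost simple algebraic group. An irreducible smooth representation of a finite central extension of $G$ is called \emph{minimal} if it is infinite-dimensional and its local character expansion involves only the zero orbit and minimal nilpotent orbits. The two halves of the Weil representation are the basic examples. Other examples give rise to the exceptional theta correspondences.

Over $\mathbb{R}$, minimal representations were classified by Tamori, in \cite{Tam19} outside type $A$ and in \cite{Tam21} in type $A$. His tools are primitive ideals and highest weights of $\mathfrak{k}$-types, and neither is available over $F$. Many $p$-adic minimal representations have been constructed \cite{Kaz90,KS90,Sav93,Rum97,Tor97}, but much less is known about whether there are others. Uniqueness was studied by Gan and Savin \cite{GS05}. For odd $p$, Loke and Savin \cite{LS08} proved that the split linear groups of types $D_n$ and $E_n$ have exactly one minimal representation, and that the linear group $G_2$ has none. For unitary representations of classical groups there is also the theory of low rank of Howe and Li \cite{Li89}.

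In this paper we solve the classification problem for every $G$ of $F$-rank at least two, every covering and every $p$, without assuming unitarity (Theorem~\ref{thm:main}). The answer is Table~\ref{table}. There $m$ is the degree of the covering, $K/F$ is a quadratic extension, $D$ is the quaternion division algebra, and $K^1$, $D^1$ are the groups of elements of norm one. We write $\Spin^*(2n)$ for the simply connected group of an $n$-dimensional skew-Hermitian space over $D$.

\begin{table}[ht]
\caption{The genuine minimal representations in rank at least two}\label{table}
\centering
\begin{tabular}{ccc}
\toprule
$G$&$m$&parameters\\\midrule
$\SL(n,F)$&$1$&characters of $F^\times$\\
$\SL(3,F)$&$2$&one point\\
$\SU(n)$ for $K/F$&$1$&$F^\times/\mathrm{N}K^\times\times\widehat{K^1}$\\
$\Sp(2n,F)$&$2$&$F^\times/F^{\times2}\times\{\pm1\}$\\
$\Spin(7)$, split or not&$2$&one point\\
$\Spin(8)$ of Witt index $2$&$1$&pairs in $\widehat{D^1}\times\widehat{D^1}$ with a trivial entry\\
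$\Spin(2n)$ of Witt index $\ge3$ $(n\ge4)$&$1$&one point\\
$\Spin^*(2n)$ $(n\ge5)$&$1$&$\widehat{D^1}$\\
${}^3D_4$, ${}^6D_4$, all forms of $E_6,E_7,E_8$&$1$&one point\\
$F_4$&$2$&one point\\
$G_2$&$3$&one point\\
\bottomrule
\end{tabular}
\end{table}

All other pairs $(G,m)$ have no genuine minimal representation. Outside the first line, every minimal representation is unitarizable. The double cover of $\SL(3,\mathbb{R})$ has a family of genuine minimal modules indexed by $\mathbb{Z}$ \cite{Tam21}; over $F$ there is only one.

The main step, Theorem~\ref{thm:FJ}, is not restricted to small representations. Suppose that the highest root subgroup is one-dimensional and that the relative root system is not of type $C$ or $BC$. The Fourier--Jacobi module $\cF(V)$ of a representation $V$, studied by Weissman \cite{Wei03}, then carries an additional action of one root subgroup (two in type $A$). If $V$ is irreducible and infinite-dimensional, then with this action $\cF(V)$ is irreducible, determines $V$, and is unitarizable exactly when $V$ is. The additional action is trivial when $(\operatorname{ad}\xi)^3=0$ on the wave front set (Theorem~\ref{thm:small}). Together with a variant for types $C$ and $BC$, this shows that a minimal representation is determined by a rational minimal orbit and a finite-dimensional representation of a cover of its stabilizer, as the orbit method predicts.

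It remains to decide which data occur. For existence we use known constructions, except for the non-split $\Spin(7)$. That group has rank two, so it is outside the range of Torasso's construction \cite{Tor97}, and its minimal representation appears to be new. We obtain it in Section~\ref{sec:spin} by gluing actions of two parabolic subgroups, a strategy due to Kazhdan and Savin \cite{Kaz90,KS90}.

We do not treat rank one. The groups of rank one with a rational minimal orbit are $\SL(2,F)$, $\SU(3)$ and certain forms of $A_3$, $D_4$ and $D_5$.

{\it Notation}: From now on $G$ has $F$-rank at least two. Deligne's extension of $G$ by the group $\mu(F)$ of roots of unity is universal \cite{Del96,GPr04}. It is therefore enough to consider its quotient $\wt G$ with kernel $\mu_m$, where $m$ divides $|\mu(F)|$, and the \emph{genuine} representations, on which $\mu_m$ acts by a fixed faithful character. A tilde denotes the inverse image in $\wt G$. Unipotent subgroups are identified with their canonical lifts. Representations are smooth and complex. We write $V_{R,\chi}$ for twisted coinvariants, $V(R)$ for the kernel of $V\to V_R$, and $\ind$ for compact induction. We fix a nontrivial character $\psi$ of $F$ and put $\psi_t(z):=\psi(tz)$. The residue field has $q$ elements.

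\section{Fourier--Jacobi modules}\label{sec:FJ}
In this section, we recover subrepresentations, isomorphisms and invariant inner products from Fourier--Jacobi modules.

Let $B=M_0U$ be a minimal parabolic subgroup, $\Phi$ the relative root system, $U_\gamma$ the root subgroups, and $\theta$ the highest root. For a simple root $\alpha$, put $P_\alpha:=\langle B,U_{-\alpha}\rangle$. The minimal nilpotent orbit has $F$-points if and only if $\dim\g_\theta=1$, which we assume. The coroot $\theta^\vee$ defines a grading $\g=\g_{-2}\oplus\cdots\oplus\g_2$ and a parabolic subgroup $P=MN$. The group $N$ is a Heisenberg group with center $Z=U_\theta\cong F$. Let $\nu$ be the character by which $P$ acts on $Z$, and $P^1=M^1N$ its kernel. Since $M$ is generated by $M_0$ and unipotent elements, we have $P=P^1B$.

Let $\omega$ be the irreducible representation of $N$ with central character $\psi$, and $\widehat M$ the fiber product of $\wt M^1$ with the metaplectic cover of $\Sp(\g_1)$. The \emph{Fourier--Jacobi module} of a representation $V$ of $\wt G$ is the $\widehat M$-module
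\[\cF(V):=\Hom_N(\omega,V_{Z,\psi}).\]
The functor $\cF$ is exact, and $V_{Z,\psi}=\omega\otimes\cF(V)$. We write $\cF_t$ when $\psi$ is replaced by $\psi_t$.

Let $\pr\colon V\to V_{Z,\psi}$ be the projection, and $V^\circ$ the part of $V(Z)$ whose $Z$-spectrum lies in the $P$-orbit of $\psi$. By the theory of equivariant sheaves \cite{BZ76}, the map $v\mapsto(p\mapsto\pr(pv))$ gives
\begin{equation}\label{eq:ind}
V^\circ\cong\ind_{\wt P^1}^{\wt P}(\omega\otimes\cF(V)).
\end{equation}
The conjugates of $Z$ generate $\wt G$. Hence some $\cF_t(V)$ is nonzero unless $\wt G$ acts trivially.

Let $\Delta_1$ be the set of simple roots not orthogonal to $\theta$. It has two elements in type $A$ and one otherwise. For $\alpha\in\Delta_1$, let $\Lambda_\alpha$ be the product of $Z$ and the $U_\gamma$ with
\[\langle\gamma,\theta^\vee\rangle=1,\qquad\langle\gamma,\alpha^\vee\rangle\le0.\]
It is an abelian normal subgroup of $B$. Extend $\psi$ to $\Lambda_\alpha$ trivially on these $U_\gamma$. This character is fixed by $B\cap M^1$. We obtain a projection
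\[\ell_\alpha\colon V\to Y_\alpha(V):=V_{\Lambda_\alpha,\psi}=\omega_\alpha\otimes\cF(V),\qquad\omega_\alpha:=\omega_{\Lambda_\alpha,\psi}.\]
The centralizer $\Lambda_\alpha^\perp$ of $\Lambda_\alpha$ in $N$ acts irreducibly on $\omega_\alpha$, and $\omega$ is induced from $\omega_\alpha$.

We say that $\Phi$ is of \emph{long type} if it is not of type $C_r$ or $BC_r$ (here $B_2=C_2$). In that case $\alpha$ is long and $\langle\theta,\alpha^\vee\rangle=1$. Thus $\nu(P)=F^\times$, $\Lambda_\alpha^\perp=\Lambda_\alpha$ and $\dim\omega_\alpha=1$. For $\gamma$ as above, $\gamma-\alpha$ is longer than $\alpha$ and so is not a root. Also $[U_{-\alpha},Z]=U_{\theta-\alpha}\subset\ker\psi$. Therefore $U_{-\alpha}$ normalizes $(\Lambda_\alpha,\psi)$, and it acts on $Y_\alpha(V)\cong\cF(V)$.

\begin{df}
A representation $V$ is \emph{adapted} if $\Phi$ is of long type, or if $\ell_\alpha$ is $U_{-\alpha}$-invariant. In the second case we let $U_{-\alpha}$ act trivially on $\cF(V)$. In both cases $\cF(V)$ becomes a module over the free product $\cW$ of $\widehat M$ and the $U_{-\alpha}$ $(\alpha\in\Delta_1)$.
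\end{df}

\begin{thm}\label{thm:FJ}
Let $V,V'$ be irreducible adapted representations of $\wt G$ with $\cF(V)\neq0$.
\begin{enumerate}
\item $\cF(V)$ is an irreducible $\cW$-module.
\item If $\cF(V)\cong\cF(V')$ as $\cW$-modules, then $V\cong V'$.
\item $V$ is unitarizable if and only if $\cF(V)$ has a $\cW$-invariant inner product.
\end{enumerate}
\end{thm}

\begin{rem}
In long type, the theorem applies to every infinite-dimensional irreducible representation. It is an analogue of Premet's correspondence between primitive ideals of $U(\g)$ and of the minimal $W$-algebra \cite{Pre07}. For $\SL(n,F)$, assertion (2) and its proof are close to the converse theorem with twists by $\GL(n-2)$ \cite{CPS99}.
\end{rem}

The theorem will follow from the next proposition.

\begin{prop}\label{prop:lift}
Let $V$ be adapted and $E$ a $\cW$-submodule of $\cF(V)$. Then
\[V[E]:=\{v\in V\mid\pr(pv)\in\omega\otimes E\text{ for all }p\in\wt P\}\]
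is a $\wt G$-submodule of $V$, and $\cF(V[E])=E$.
\end{prop}
\begin{proof}
The space $V[E]$ is $\wt P$-stable, and $\pr(V[E])=\omega\otimes E$ by \eqref{eq:ind}. Let $\alpha\in\Delta_1$. Since $\omega$ is irreducible, $\pr(v)$ lies in $\omega\otimes E$ if and only if $\ell_\alpha(nv)\in\omega_\alpha\otimes E$ for all $n\in N$. Since $\omega\otimes E$ is $\wt P^1$-stable and $P=P^1B$, we get
\[V[E]=\{v\mid\ell_\alpha(gv)\in\omega_\alpha\otimes E\text{ for all }g\in\wt B\}.\]
As $E$ is $U_{-\alpha}$-stable, we may replace $\wt B$ here by $U_{-\alpha}\wt B$. This set is dense in $\wt P_\alpha$, and $g\mapsto\ell_\alpha(gv)$ is locally constant. So we may replace it by $\wt P_\alpha$. Hence $V[E]$ is $\wt P_\alpha$-stable. The groups $\wt P$ and $\wt P_\alpha$ $(\alpha\in\Delta_1)$ generate $\wt G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FJ}]
Assertion (1) is immediate from Proposition~\ref{prop:lift}. For (2), apply the proposition to the graph of an isomorphism, viewed in $\cF(V\oplus V')$. We get a submodule of $V\oplus V'$ other than $0$, $V$, $V'$ and $V\oplus V'$. Hence $V\cong V'$.

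We prove (3). An $\widehat M$-invariant inner product on $\cF(V)$ gives inner products on $V_{Z,\psi}$ and $Y_\alpha(V)$. Put $R:=\Lambda_\alpha^\perp(B\cap M^1)$. For $v\in V$, induction in stages gives
\begin{equation}\label{eq:norm}
I(v):=\int_{\wt P^1\backslash\wt P}\|\pr(pv)\|^2\,dp=\int_{\wt R\backslash\wt B}\|\ell_\alpha(bv)\|^2\in[0,\infty].
\end{equation}
The last integrand is a density on $R\backslash B$. The function $I$ is $\wt P$-invariant, and it is finite and positive definite on $V^\circ$.

The product $R':=RU_{-\alpha}$ is a group, and $R\backslash B$ is open in $R'\backslash P_\alpha$ with complement of measure zero. The unipotent group $U_{-\alpha}$ fixes the base point with Jacobian one. Suppose that $U_{-\alpha}$ acts isometrically on $\cF(V)$. Then $g\mapsto\|\ell_\alpha(gv)\|^2$ is a density on $R'\backslash P_\alpha$ with integral $I(v)$. So $I$ is $\wt P_\alpha$-invariant. If this holds for all $\alpha\in\Delta_1$, the subspaces $\{I<\infty\}$ and $\{I=0\}$ are $\wt G$-stable. They must be $V$ and $0$, and $V$ is unitarizable.

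Conversely, let $V$ be unitary. Vectors with disjoint $Z$-spectra are orthogonal. Hence, by \eqref{eq:ind}, the square of the norm on $V^\circ$ is given by \eqref{eq:norm} for some $\widehat M$-invariant inner product on $\cF(V)$. It remains to see, in long type, that each $u\in U_{-\alpha}$ is isometric.

Let $y\in Y_\alpha(V)$, and let $\Sigma$ be a small compact transversal to $\wt R$ in $\wt B$ through $1$. Take $v\in V^\circ$ such that $\ell_\alpha(bv)$ equals $y$ on $\Sigma$ and vanishes outside $\wt R\Sigma$. The spectrum of $ZU_{\theta-\alpha}$ on $v$ is close to $\psi$, which $u$ fixes. Thus $uv\in V^\circ$. The function $\ell_\alpha(buv)$ is supported near $\wt R$. For $b$ near $1$ we have $bu=rb'$ with $r\in\wt R'$ near $u$ and $b'\in\wt B$ near $1$. If $\Sigma$ is small enough, it follows that $I(v)=\operatorname{vol}(\Sigma)\|y\|^2$ and $I(uv)=\operatorname{vol}(\Sigma)\|uy\|^2$. Therefore $\|uy\|=\|y\|$.
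\end{proof}

\section{Minimal representations}\label{sec:minimal}
In this section, we show that the groups $U_{-\alpha}$ act trivially for small representations, and we attach an orbit datum to each minimal representation.

Identify $\g$ with its dual. For $V$ irreducible, let $c_\cO$ be the coefficients of the local character expansion. The wave front set $\WF(V)$ is the closure of the union of the orbits with $c_\cO\ne0$. We use the theorem of M\oe glin and Waldspurger \cite{MW87}, extended to $p=2$ in \cite{Var14} and to coverings in \cite{Pat15}, in the following form.

\begin{itemize}
\item[(MW)] Let $\lambda$ be a cocharacter without weight $1$ on $\g$, and $N_\lambda$ the unipotent group of positive weights. Let $\xi\in\g$ have weight $-2$, and view it as a character of $N_\lambda$. If $V_{N_\lambda,\xi}\neq0$, then $\xi\in\WF(V)$. If the orbit $\cO$ of $\xi$ is open in $\WF(V)$, then $\dim V_{N_\lambda,\xi}=c_\cO>0$. The same holds for $\cF_t(V)$ and the element of $\g_{-2}$ which defines $\psi_t$.
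\end{itemize}

\begin{thm}\label{thm:small}
Let $\Phi$ be of long type, and $V$ an infinite-dimensional irreducible representation with $(\operatorname{ad}\xi)^3=0$ for all $\xi\in\WF(V)$. Then each $U_{-\alpha}$ acts trivially on $\cF(V)$. Hence the $\widehat M$-module $\cF(V)$ is irreducible, it determines $V$ among such representations, and it is unitarizable if and only if $V$ is.
\end{thm}
\begin{proof}
Put $\lambda:=2(\theta^\vee-\alpha^\vee)$. Then $N_\lambda=\Lambda_\alpha(N_\lambda\cap M)U_{-\alpha}$ is a Heisenberg group with center $U_{\theta-\alpha}$, and $N_\lambda\cap M\subset U$. So $N_\lambda$ acts on $Y_\alpha(V)$ through its abelian quotient.

Suppose that $U_{-\alpha}$ acts nontrivially. Then $V_{N_\lambda,\xi}\neq0$ for some $\xi=f+x+y$, where $0\ne f\in\g_{-\theta}$, $0\neq y\in\g_\alpha$, and $x$ is a sum of root vectors of $M$. By (MW), $\xi\in\WF(V)$. Let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple of $\theta$. Then
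\[[\xi,e]=-h,\qquad[\xi,h]=2f-y,\qquad[\xi,2f-y]=-3[f,y]-[x,y].\]
The last element has the nonzero component $-3[f,y]$ in $\g_{-1}$. This is a contradiction. The remaining assertions follow from Theorem~\ref{thm:FJ}.
\end{proof}

The condition in the next lemma is close to the weak minimality of \cite{GS05}.

\begin{lem}\label{lem:finite}
An infinite-dimensional irreducible representation $V$ is minimal if and only if every $\cF_t(V)$ is finite-dimensional.
\end{lem}
\begin{proof}
The ``only if'' part follows from (MW). For the converse, put $2d:=\dim\g_1$, so that the minimal orbit has dimension $2d+2$. Choose conjugates $Z_i$ of $Z$ with $\g=\bigoplus_i\operatorname{Lie}Z_i$, and a lattice $\mathcal L$ adapted to this decomposition. For large $n$, put $K_n:=\exp(\varpi_F^n\mathcal L)\subset\wt G$, where $\varpi_F$ is a uniformizer. The group $K_{n-1}/K_n$ is abelian and generated by the $Z_i\cap K_{n-1}$. So $V^{K_n}$ is the sum of $V^{K_{n-1}}$ and the subspaces on which some $Z_i\cap K_{n-1}$ acts by nontrivial characters.

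Consider one such subspace, say with $Z_i=Z$. A vector in it is determined by its images in the $V_{Z,\psi_t}$ with $|t|$ of order $q^n$. It is enough to take $O(q^n)$ values of $t$, which represent the cosets of $\nu(P\cap K_n)$. Each image lies in the space of $(N\cap K_n)$-fixed vectors, whose dimension is $O(q^{nd})$ by the Schr\"odinger model. Hence $\dim V^{K_n}=O(q^{n(d+1)})$. On the other hand, the leading coefficients $c_\cO$ are positive, so $\dim V^{K_{2n}}$ grows like $q^{n\dim\WF(V)}$. Thus $\dim\WF(V)\le2d+2$.
\end{proof}

The rational minimal orbits correspond to the classes $t\in F^\times/\nu(P)$. By a \emph{datum} we mean such a class together with an irreducible finite-dimensional representation $E$ of $\widehat M$ for which $\omega\otimes E$ is a genuine representation of $\wt P^1$. Here $\omega$ is formed with $\psi_t$.

\begin{prop}\label{prop:data}
Let $V$ be minimal. Then $\cF_t(V)\ne0$ for exactly one class $t$, and $(t,\cF_t(V))$ is a datum. It determines $V$. Moreover, $V$ is unitarizable if and only if $\cF_t(V)$ is, and this is automatic unless $G=\SL(n,F)$.
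\end{prop}
\begin{proof}
After changing $\psi$, we may assume $\cF(V)\ne0$. We claim that $\ell_\alpha$ is $U_{-\alpha}$-invariant. In long type this is Theorem~\ref{thm:small}.

Otherwise we can write $\theta=2e_1$, $\alpha=e_1-e_2$ and $\Lambda_\alpha=ZU_{e_1+e_2}$. For $i=1,2$, let $N_i$ be generated by the root subgroups for $2e_i$, $e_i$ and $e_i\pm e_j$ $(j\ge3)$. Then $Y:=Y_\alpha(V)$ is a finite multiple of the irreducible $N_1$-module $\omega_\alpha$. The torus $(2e_2)^\vee$ centralizes $N_1$ and contracts $N_2$ and $U_{-\alpha}$.

Since $[N_2,N_1]\subset U_{e_1+e_2}$, the group $N_2$ acts on $Y$ through the finite-dimensional space $\Hom_{N_1}(\omega_\alpha,Y)$. The kernel of this action is open and normalized by the torus, so it is all of $N_2$. Hence $Y=V_{\Lambda_\alpha N_2,\psi}$, where $\psi$ is trivial on $N_2$. The group $U_{-\alpha}$ normalizes $(\Lambda_\alpha N_2,\psi)$, and $[U_{-\alpha},N_1]\subset U_{e_1+e_2}N_2$. The same argument now shows that $U_{-\alpha}$ acts trivially on $Y$. This proves the claim.

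Thus Theorem~\ref{thm:FJ} applies with $\cW$ replaced by $\widehat M$. The submodule $V[0]$ is proper, hence zero. It contains the parts of $V(Z)$ which belong to the other classes $t$, so these vanish. Finally, unless $G=\SL(n,F)$, the quotient of $M^1$ by the subgroup generated by unipotent elements is compact. Unipotent elements act trivially on a finite-dimensional smooth representation, so every datum is then unitarizable.
\end{proof}

\section{Classification of minimal representations}\label{sec:class}
In this section, we state the classification and prove it except for two spin groups.

\begin{thm}\label{thm:main}
Let $G$ have $F$-rank at least two. The $m$-fold cover $\wt G$ has a genuine minimal representation if and only if $(G,m)$ appears in Table~\ref{table}. In that case, the datum of Proposition~\ref{prop:data} gives a bijection from the set of isomorphism classes of such representations onto the set in the last column. All of them are unitarizable, except those of $\SL(n,F)$ with $m=1$ which correspond to non-unitary characters.
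\end{thm}

\begin{rem}\label{rem:known}
We quote the existence of a minimal representation of some cover in the following cases: split $\Spin(7)$, $\Spin(2n)$ of Witt index at least three, and the exceptional groups of rank at least three \cite{KS90,Tor97}; the triality groups \cite{Kaz90}; the form of $E_6$ of rank two \cite{GS05,GS21}; and $G_2$ when $\mu_3\subset F$ \cite{Sav93,GRS97}. The exhaustion and uniqueness statements do not depend on these results.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for $\Spin(7)$ and $\Spin(8)$ of Witt index two]
By Tits' tables \cite{Tit66}, the groups with $\dim\g_\theta=1$ are those of Table~\ref{table} and $\Spin(2n+1)$ with $n\ge4$.

\emph{The degree of the covering.} Suppose that a datum $E$ exists. Let $H$ be an isotropic $F$-simple factor of the derived group of $M$. There is one unless $G=\SL(3,F)$. Let $k$ and $k'$ be the Dynkin indices of an absolutely simple factor of $H$ in $G$ and in $\Sp(\g_1)$. By the functoriality of Deligne's extension \cite{Del96} and its universality for $H$, the two covers which make up $\widehat M$ restrict to classes of orders $m/\gcd(m,k)$ and $2/\gcd(2,k')$ in $H^2(H,\mathbb{C}^\times)$. The group $H$ is generated by unipotent elements, and these act trivially on $E$. So the two orders are equal. The pairs $(k,k')$ are as follows.
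\[
\begin{array}{c|c@{\qquad}c|c}
A_n\ (n\ge3)&(1,2)&D_n&(1,2n-4),\ (1,4)\\
B_3&(1,3),\ (2,8)&E_6,\ E_7,\ E_8&(1,6),\ (1,8),\ (1,12)\\
B_n\ (n\ge4)&(1,2n-3),\ (1,4)&F_4&(1,5)\\
C_n&(1,1)&G_2&(3,10)
\end{array}
\]
In type $B_n$ the first factor is always isotropic, and for $n\ge4$ so is the second. Hence there is no datum for $B_n$ $(n\ge4)$. We get $m=2$ for $B_3$, $C_n$ and $F_4$, and $m\in\{1,3\}$ for $G_2$. In all other cases except $\SL(3,F)$ we get $m=1$.

\emph{Groups with one datum.} For the groups in Remark~\ref{rem:known}, $\nu$ is surjective and $M^1$ is generated by unipotent elements. So there is at most one datum for each $m$. By Proposition~\ref{prop:data}, it only remains to exclude $G_2$ with $m=1$. For odd $p$ this is \cite{LS08}; here is a proof for all $p$.

Let $V$ be a minimal representation of $G_2(F)$, and $\beta$ the short simple root. Let $U'$ be the unipotent group of the roots which are positive on $\beta^\vee$. By (MW), $V_{ZU',\psi}$ is a nonzero quotient of the line $Y_\alpha(V)$. On this line, $\beta^\vee(a)$ acts with absolute value $|\det(\beta^\vee(a)\,|\,N/\Lambda_\alpha)|^{-1/2}=|a|^2$. Its modulus on $U'$ is $|a|^{10}$. Conjugating $U'$ to standard position, we find that the normalized Jacquet module of $V$ for $P_\alpha$ has a generic constituent $\tau$ whose real central exponent takes the value $-3$ on $3\alpha^\vee+2\beta^\vee$.

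If $\tau$ is cuspidal, this is the point $s=-3/2$ in Shahidi's normalization. Reducibility occurs only for $s\in\{0,\pm1/2,\pm1\}$ \cite[Theorem 8.1]{Sha90}. So $V$ is fully induced and hence generic, a contradiction. Suppose that $\tau$ is not cuspidal. By (MW), $U_\beta$ acts trivially on $V_N$. So every real exponent $\lambda$ of $V$ has $\langle\lambda,\beta^\vee\rangle=-1$, and those of $\tau$ have $\langle\lambda,\alpha^\vee\rangle=-1/3$. This is impossible, because a generic non-cuspidal irreducible representation of $\GL(2,F)$ has an exponent with $\langle\lambda,\alpha^\vee\rangle\ge0$.

\emph{The group $\SL(n,F)$ with $m=1$.} Here $M^1=\{\diag(a,g,a)\}$, and the data are the characters of $a\in F^\times$. Let $\pi_\chi$ be the space of locally constant functions on $F^n\setminus\{0\}$ which are homogeneous for $\chi^{-1}|\cdot|^{-n/2}$. Choose $\alpha$ so that $\Lambda_\alpha$ is the last column. It acts by translations on the chart $x_n=1$ and trivially on $x_n=0$. Hence $\cF(\pi_\chi)$ is one-dimensional, and one finds that $M^1$ acts on it by $\chi(a)$. By Lemma~\ref{lem:finite}, the infinite-dimensional constituent of $\pi_\chi$ is minimal with this datum.

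\emph{The groups $\Sp(2n,F)$, $\SU(n)$ and $\Spin^*(2n)$ $(n\ge5)$.} Put $\mathbb{D}=F,K,D$ respectively. Then $\nu(P)=\{x\bar x\mid x\in\mathbb{D}^\times\}$, and the quotient of $M^1$ by the subgroup generated by unipotent elements is $\mathbb{D}^1$. So the data are those in the table. Consider the Weil representation for the dual pair whose second member is the isometry group $\mathbb{D}^1$ of a line. In the mixed model, its Fourier--Jacobi module is, up to a twist, the space of functions on a sphere in $\mathbb{D}$. After scaling the line, this sphere is nonempty for any given $t$, and we obtain the regular representation of $\mathbb{D}^1$. Thus every datum belongs to an irreducible summand. That summand is minimal by Lemma~\ref{lem:finite}.

\emph{The group $\SL(3,F)$ with $m>1$.} Let $V$ be minimal. The lifts of $z(a):=\diag(a,a^{-2},a)\in M^1$ act on $\cF(V)$ with eigenvalues of absolute value $|a|^{-3c}$ for some $c\in\mathbb{R}$. By Theorem~\ref{thm:small}, the two spaces $Y_\alpha(V)$ are the Whittaker modules of the Jacquet modules along $U_{21}U_{23}$ and $U_{12}U_{32}$. These are opposite radicals for the Levi subgroup $L'\cong\GL(2,F)$ with center $M^1$. The action of $z(a)$ on the two spaces $Y_\alpha(V)$ is that on $\cF(V)$ multiplied by $|a|^{-3/2}$ and $|a|^{3/2}$, up to unitary factors. Every genuine irreducible representation of $\wt L'$ is generic. So all constituents of the two normalized Jacquet modules have central exponents
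\begin{equation}\label{eq:exp}
|a|^{3/2-3c}\quad\text{and}\quad|a|^{-3/2-3c},
\end{equation}
respectively. These differ, and $L'$ is its own normalizer. Hence the cuspidal support of $V$ is not on $\wt L'$, and $V$ is a constituent of a principal series. By \eqref{eq:exp}, its only real exponent for $B$ is
\[\lambda=(c-1/2,\ -2c,\ c+1/2).\]
This is the weight denoted $\lambda(2,-3c)$ in \cite{Tam21}.

Let $\chi$ be a character of the center of $\wt M_0$ occurring in the Jacquet module. If $\lambda_i\ne\lambda_{i+1}$, then the principal series of the $i$-th Levi subgroup is reducible, since otherwise the reflected exponent would occur too. By \cite[Section I.2]{KP84}, this forces $\chi(\alpha_i^\vee(x^m))=|x|^{\pm1}$. So both differences $\lambda_i-\lambda_{i+1}$ lie in $\{0,\pm1/m\}$. Their sum is $-1$. Therefore $m=2$, $c=0$, and $\chi(\alpha_i^\vee(x^2))=|x|^{-1}$ for $i=1,2$. The elements $\alpha_i^\vee(x^2)$ and $\mu_2$ generate the center of $\wt M_0$, so $\chi$ is determined. Since $\chi$ is regular, its principal series has a unique irreducible subrepresentation. Hence $V$ is unique, and it is unitarizable because $c=0$. It is the exceptional representation of \cite{KP84}.

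For existence, take the Jacquet module of the minimal representation of the split $\wt{\Spin}(7)$ for the Levi subgroup of type $A_2$. By (MW), it is nonzero and not generic. Its irreducible $\wt{\SL}(3,F)$-subquotients are genuine and not generic, hence minimal.
\end{proof}

\section{Minimal representations of spin groups of rank two}\label{sec:spin}
In this section, we prove the rest of Theorem~\ref{thm:main}. Write $\mathrm{N}$ for the reduced norm of $D$, and $D_0$ for the space of elements of trace zero. Let $X$ be $D$ or $D_0$, and $G$ the spin group of the sum of $(X,\mathrm{N})$ and two hyperbolic planes. We have seen that $m=1$ for $X=D$ and $m=2$ for $X=D_0$.

The simple roots are a short root $\alpha\in\Delta_1$ and a long root $\beta$. We have $\nu(P)=F^\times$ and $M^1=L_\beta\times H$, where $L_\beta\cong\SL(2,F)$ and $H=\Spin(X)$. So a datum amounts to an irreducible genuine representation $E$ of $\wt H$. Put $B_\beta:=B\cap L_\beta$.

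We realize $L:=\langle U_\alpha,U_{-\alpha}\rangle$ in $\SL(2,D)$, so that $U_\alpha$ and $U_{-\alpha}$ consist of
\[n(u):=\begin{pmatrix}1&0\\u&1\end{pmatrix},\qquad n^-(u):=\begin{pmatrix}1&u\\0&1\end{pmatrix}\qquad(u\in X).\]
Then $H$ consists of the $\diag(h_1,h_2)$ with $h_i\in D^1$, where $h_1=h_2$ if $X=D_0$. For $u\neq0$, put
\[w(u):=n^-(-u^{-1})\,n(u)\,n^-(-u^{-1})\in\wt L.\]
It lifts $\left(\begin{smallmatrix}0&-u^{-1}\\u&0\end{smallmatrix}\right)$, and $w(u)^{-1}=w(-u)$.

The radical $A=ZU_{\alpha+\beta}U_\beta$ of $P_\alpha$ is abelian. Its characters are triples $(t,v,s)\in F\times X\times F$, and $L$ acts transitively on the cone $C:=\{ts=\mathrm{N}v\}\setminus\{0\}$. Put $x_t:=(t,0,0)$ and $y_s:=(0,0,s)$. Then
\[n(u)x_t=(t,tu,t\mathrm{N}u),\qquad w(u)x_t=y_{t\mathrm{N}u}.\]
The cone is the disjoint union of $C^\circ:=\{n(u)x_t\}$ and $\{y_s\}$.

Let $E$ be a datum. The $\wt P$-module $\cS^\circ:=\ind_{\wt P^1}^{\wt P}(\omega\otimes E)$ has $A$-spectrum $C^\circ$, and its fiber at $x_1$ is $E$. Letting $U_{-\alpha}$ act trivially on this fiber, we get a $\wt P_\alpha$-equivariant vector bundle $\cE$ on $C$. Put
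\[\cS:=C_c^\infty(C,\cE),\qquad\cK:=C_c^\infty(\{y_s\},\cE)=\cS/\cS^\circ.\]
For a section $f$, put $f_t(u):=(n(u)^{-1}f)(x_t)$. When $f\in\cS$, this is the image of $f$ in $\cS_{Z,\psi_t}=C_c^\infty(X)\otimes\cE_{x_t}$. The group $\wt L_\beta$ acts on the first factor by the Weil representation $\Omega_t$ of the form $t\mathrm{N}$. Define a $\wt B_\beta$-equivariant map
\[\gamma_t\colon\cK\to C_c^\infty(X)\otimes\cE_{x_t},\qquad\gamma_t\kappa(u):=w(u)^{-1}\kappa(y_{t\mathrm{N}u}).\]
Suppose that $f$ is fixed by an open subgroup of $\wt L$. For large $u$ it is fixed by $n^-(u^{-1})$, so
\begin{equation}\label{eq:germ}
f_t(u)=w(u)^{-1}f(y_{t\mathrm{N}u})\quad\text{for all $t$ and all $u$ outside a compact set.}
\end{equation}
If $f\in\cS$ has image $\kappa$ in $\cK$, it follows that $f_t=\gamma_t\kappa$ for small $t$, because both sides then vanish on that compact set. We consider the condition
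\begin{itemize}
\item[$(*)$] the action of $\wt B_\beta$ on $\cK$ extends to $\wt L_\beta$ so that every $\gamma_t$ is equivariant.
\end{itemize}

\begin{lem}\label{lem:star}
\begin{enumerate}
\item If $(*)$ holds, then the action of $\wt B$ on $\cS$ extends to $\wt P$.
\item If $E$ is nontrivial and is the datum of a minimal representation, then $(*)$ holds.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The group $\wt P$ acts on all sections $(f_t)$ of the sheaf on $F^\times$ which underlies $\cS^\circ$. The space $\cS$ consists of those which vanish for large $t$ and equal some $\gamma_t\kappa$ for small $t$. By $(*)$, it is stable under $\wt L_\beta$.

(2) Let $V$ be the minimal representation. Every nontrivial character of $A$ is $L$-conjugate to one with $t\ne0$, and $\ell_\alpha$ is $U_{-\alpha}$-invariant. Hence $V(A)=\cS$ and $V_Z/\cK=V_A$. By (MW), $U_\alpha$ acts trivially on $V_A$, and so does the group $\wt L$ generated by its conjugates. If $X=D_0$, this group contains $\mu_2$, so $V_A=0$. If $X=D$, it follows that $\cK$ is the sum of the nontrivial $H$-isotypic components of $V_Z$.

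In both cases $\cK$ is $\wt L_\beta$-stable. For $g\in\wt L_\beta$ and $\kappa\in\cK$, we get $\gamma_t(g\kappa)=\Omega_t(g)\gamma_t\kappa$ for small $t$. When $a$ is a square, $\theta^\vee(a)$ commutes with $\wt L_\beta$, acts on $\cK$ by a scalar, and multiplies $t$ by $a^{-2}$. So the identity holds for all $t$.
\end{proof}

Let $\mathfrak P$ be the maximal ideal of the maximal order of $D$. The \emph{level} of an irreducible representation of $D^\times$ is the least $l\ge0$ such that it is trivial on $1+\mathfrak P^{l+1}$. Suppose that the dimension exceeds one and that twisting cannot lower the level. Then the dimension is
\begin{equation}\label{eq:dim}
2q^{l/2}\quad(l\text{ even}),\qquad(q+1)q^{(l-1)/2}\quad(l\text{ odd})
\end{equation}
by \cite{Car84}. This is an increasing function of $l$.

\begin{prop}\label{prop:8}
Let $X=D$. The datum $E_1\otimes E_2$ of $H=D^1\times D^1$ belongs to a minimal representation if and only if $E_1$ or $E_2$ is trivial.
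\end{prop}
\begin{proof}
Since $G\cong\Spin^*(8)$, the Weil representation realizes all data which are trivial on one given factor, as in Section~\ref{sec:class}. A reflection of $X$ interchanges the two factors. This proves the ``if'' part.

Conversely, let $E_1\otimes E_2$ be a nontrivial datum which occurs. Choose irreducible representations $\sigma_i$ of $D^\times$ containing $E_i$. Conjugation by $D^\times\times D^\times$ on $H$ is induced by automorphisms of $G$ which preserve $B$ and fix $Z$ pointwise. So every summand of $\sigma_1\otimes\sigma_2|_H$ occurs, and $(*)$ holds for their direct sum.

Identify all the $\cE_{x_t}$ with $\sigma_1\otimes\sigma_2$, so that $\diag(d_1,d_2)\in L$ acts by $\sigma_1(d_1)\otimes\sigma_2(d_2)$. Identify $\cE_{y_s}$ with $\cE_{x_s}$ by $w(1)$. As $w(u)^{-1}w(1)=\diag(u^{-1},u)$, we have
\[\gamma_t\kappa(u)=(\sigma_1(u)^{-1}\otimes\sigma_2(u))\,\kappa(t\mathrm{N}u).\]
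For $d\in D^\times$, the substitution $u\mapsto du$ intertwines $\Omega_t$ with $\Omega_{t\mathrm{N}d}$, and
\[\gamma_t\kappa(du)=(1\otimes\sigma_2(d))\,\gamma_{t\mathrm{N}d}\bigl((\sigma_1(d)^{-1}\otimes1)\kappa\bigr)(u).\]
The maps $\gamma_t$ are injective, so $\sigma_1(d)\otimes1$ commutes with $L_\beta$ on $\cK$. The substitution $u\mapsto ud$ shows the same for $1\otimes\sigma_2(d)$. Hence $L_\beta$ acts on $\cK=C_c^\infty(F^\times)\otimes\sigma_1\otimes\sigma_2$ through the first factor.

Put $\Pi:=\sigma_1^\vee\otimes\sigma_2$, a representation of $D^\times$. The Weyl element gives an operator $J$ on $C_c^\infty(F^\times)$ with the following property: for every matrix coefficient $\phi$ of $\Pi$, the Fourier transform of $\phi(u)k(\mathrm{N}u)$ is $\phi(u)Jk(\mathrm{N}u)$. Let $\rho$ be an irreducible constituent of $\Pi$, and take $\phi=\operatorname{tr}\rho/\dim\rho$. Evaluating at $c\in F^\times$, we see that
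\[\int_D\psi(c\Trd u)\,\phi(u)\,k(\mathrm{N}u)\,du\]
does not depend on $\rho$. Trace and norm separate conjugacy classes, so $\phi$ does not depend on $\rho$. Thus $\Pi$ is isotypic. By the uniqueness of trilinear forms \cite{DPr90}, it is irreducible.

Suppose that both $\sigma_i$ have dimension greater than one, and twist them to have minimal level. The level of $\Pi$ is at most the larger of their levels. By \eqref{eq:dim}, $\dim\Pi\le\max_i\dim\sigma_i$, which is absurd. So some $\sigma_i$ is a character, and it is trivial on $D^1$.
\end{proof}

From now on, let $X=D_0$, so that $H=D^1$. Let $(\cdot,\cdot)$ be the Hilbert symbol, and $\eta_K$ the quadratic character of $K/F$. If $u,u'\in D_0\setminus\{0\}$ have the same norm, then $u'=d^{-1}ud$ for some $d\in D^\times$. We put
\[\epsilon(u,u'):=(u^2,\mathrm{N}d).\]
This does not depend on $d$, and $\epsilon(u,u')\epsilon(u',u'')=\epsilon(u,u'')$.

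\begin{lem}\label{lem:split}
For $h\in D^1$, choose $u\in D_0\setminus\{0\}$ with $uh\in D_0$. Then
\[\iota(h):=\epsilon(u,uh)\,w(u)^{-1}w(uh)\]
does not depend on $u$. The map $\iota$ is a continuous splitting of $\wt H$, and its image is normalized by $\wt M_0$.
\end{lem}
\begin{proof}
Any two choices of $u$ lie in a plane $jK\subset D_0$, where $K$ is a quadratic subfield containing $h$. The elements $n(u),n^-(u)$ with $u\in jK$ generate a copy of $\SL(2,K)$ of Dynkin index one. So its inverse image is the metaplectic cover. Steinberg's relations give
\[w(jb)^{-1}w(jbh)=(b,h)_K\,w(j)^{-1}w(jh)\qquad(b\in K^\times).\]
Write $h=y/\bar y$ with $y\in K^\times$. Then $(b,h)_K=(b,\mathrm{N}y)_K=(\mathrm{N}b,\mathrm{N}y)$. Also $jbh=y^{-1}(jb)y$, so $\epsilon(jb,jbh)=(j^2\mathrm{N}b,\mathrm{N}y)$. The product of these two signs does not depend on $b$. Hence $\iota$ is well defined.

Given $h_1,h_2$, there is a nonzero $u\in D_0$ with $uh_1^{-1},uh_2\in D_0$. Computing $\iota(h_1)$ and $\iota(h_1h_2)$ with $uh_1^{-1}$, and $\iota(h_2)$ with $u$, we get $\iota(h_1)\iota(h_2)=\iota(h_1h_2)$. Continuity at $1$ follows because $u$ can be taken in a fixed compact subset of $D_0\setminus\{0\}$. Finally, an element of $\wt M_0$ conjugates $w(u)$ to $w(cd^{-1}ud)$ for some fixed $c\in F^\times$ and $d\in D^\times$, and this substitution preserves $\epsilon$.
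\end{proof}

\begin{prop}\label{prop:7}
Let $X=D_0$. Exactly one datum belongs to a minimal representation, namely the genuine character of $\wt H$ which is trivial on $\iota(D^1)$.
\end{prop}

The uniqueness part uses the following lemma.

\begin{lem}\label{lem:tori}
Let $\rho$ be an irreducible representation of $D^\times/F^\times$ which has a nonzero $K^\times$-fixed vector for exactly one quadratic extension $K=K_0$. Then $\rho=\eta_{K_0}\circ\mathrm{N}$.
\end{lem}
\begin{proof}
Let $\pi$ be the Jacquet--Langlands transfer of $\rho$. For $\eta^2=1$, put $e(\eta):=\eta(-1)\,\varepsilon(1/2,\pi\otimes\eta)\in\{\pm1\}$. By \cite{Tun83,Sai93}, $\rho$ has a $K^\times$-fixed vector if and only if $e(\eta_K)\ne e(1)$. It follows that $\rho':=\rho\otimes(\eta_{K_0}\circ\mathrm{N})$ has a $K^\times$-fixed vector for every $K$. If $\rho'$ is a character, it is therefore trivial.

Suppose $\dim\rho'>1$. Let $l$ be its level, so that its conductor is $l+2$. The signs $e'$ attached to $\rho'$ satisfy $e'(\eta)=-e'(1)$ for all $\eta\ne1$. An unramified quadratic twist changes an $\varepsilon$-factor exactly when the conductor is odd. So $l$ is odd, and every ramified quadratic twist of $\rho'$ has even level. If $\eta$ has conductor $c\ge1$, that twist has level $\max(l,2c-2)$. There is a quadratic $\eta$ with $c=1$ if $p$ is odd, and with $c=2$ if $p=2$. Hence $p=2$, $l=1$, and $\dim\rho'=q+1$.

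The units of $D$ act on $(1+\mathfrak P)/(1+\mathfrak P^2)\cong\mathbb{F}_{q^2}$ through $\mu_{q+1}$. As $q$ is even, this group permutes the $\mathbb{F}_q$-lines simply transitively. So $\rho'|_{1+\mathfrak P}$ is a sum of $q+1$ nontrivial characters, exactly one of which is trivial on each line. Let $\varpi$ be a uniformizer of $D$. For $g\in1+\mathfrak P$, the principal units of $F(\varpi g)$ map onto the line of $\varpi$. So the fixed vectors of all the tori $F(\varpi g)^\times$ lie in the same one-dimensional eigenspace. This eigenspace is then fixed by $\varpi$ and by every $\varpi g$, hence by $1+\mathfrak P$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:7}]
Let $\cK_s\subset\cK$ be the part supported on the square class of $s$. Recall that $\mathrm{N}(D_0\setminus\{0\})$ is the complement of $-F^{\times2}$ in $F^\times$.

\emph{Uniqueness.} Let $E$ be the datum of a minimal representation, so that $(*)$ holds. Since $\cK_{U_\beta}=0$, the $\wt L_\beta$-module $\cK$ is a sum of irreducible cuspidal representations. Suppose that the spectrum of an irreducible submodule contains two square classes $s,s'$. Then $\gamma_{-s'}$ is nonzero on its part over $s$ and zero on its part over $s'$, which is impossible. Hence each $\cK_s$ is $\wt L_\beta$-stable.

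Fix $u_0\in D_0\setminus\{0\}$ and put $s:=\mathrm{N}u_0$. Let $\mathcal T$ be the largest submodule of $\Omega_1$ supported on $\{\mathrm{N}u\in sF^{\times2}\}$. Then $\gamma_1(\cK_s)\subset\mathcal T\otimes E$, and $\mathcal T$ is stable under conjugation by $D^\times$. Every irreducible $D^\times$-submodule of $\mathcal T$ has an $F(u_0)^\times$-fixed vector, as one sees by evaluating at multiples of $u_0$.

Let $y\in D_0\setminus\{0\}$ with $\mathrm{N}y\notin sF^{\times2}$, and let $\phi\in\mathcal T$ be fixed by $F(y)^\times$. For every $k\in C_c^\infty(F)$, the function $\phi(u)k(\mathrm{N}u)$ lies in $\mathcal T$, so its Fourier transform vanishes on $Fy$. Hence $\phi$ has integral zero over the level sets of $(\mathrm{N}u,\Trd(uy))$. These are the $F(y)^\times$-orbits, so $\phi=0$.

By Lemma~\ref{lem:tori}, $D^\times$ acts on $\mathcal T$ by $\eta_{F(u_0)}\circ\mathrm{N}$. Thus $\gamma_1\kappa(u')=\epsilon(u_0,u')\gamma_1\kappa(u_0)$ whenever $\mathrm{N}u'=\mathrm{N}u_0$. Since $u_0$ and $\kappa$ are arbitrary, $\iota(D^1)$ acts trivially on $E$.

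\emph{Existence: the action of $\wt P$.} Let $E$ be the genuine character which is trivial on $\iota(D^1)$. By Lemma~\ref{lem:split}, $\iota(D^1)$ acts trivially on every $\cE_{x_t}$. If $-st$ is a square, then $\gamma_t$ vanishes on $\cK_s$. Otherwise $\gamma_t$ maps $\cK_s$ isomorphically onto
\[\{\phi\in C_c^\infty(D_0)\mid\phi(d^{-1}ud)=(-st,\mathrm{N}d)\,\phi(u)\}\subset\Omega_t.\]
This is the theta lift of a nontrivial quadratic character of $D^\times/F^\times$. By Waldspurger \cite{Wal91}, such a lift is an odd Weil representation. Its spectrum shows that it is the odd Weil representation for $\psi_s$, so it does not depend on $t$. The only $\wt B_\beta$-endomorphisms of an odd Weil representation are scalars. Hence all these $\gamma_t$ induce the same action of $\wt L_\beta$ on $\cK_s$. So $(*)$ holds, and $\wt P$ acts on $\cS$ by Lemma~\ref{lem:star}.

\emph{Existence: the braid relation.} Let $\dot s_\alpha,\dot s_\beta\in\wt G$ represent the simple reflections. The element $\dot w:=\dot s_\beta\dot s_\alpha\dot s_\beta^{-1}$ normalizes $\wt M_0$ and each of $U_{\pm\alpha}$. Write $g':=\dot wg\dot w^{-1}$, and let $T$ be the product of the three corresponding operators on $\cS$. By Tits' presentation of a group with a BN-pair \cite[II.1.7]{Ser80}, the actions of $\wt P$ and $\wt P_\alpha$ extend to $\wt G$ as soon as
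\begin{equation}\label{eq:braid}
Tg=g'T\qquad\text{for }g\in\wt L\wt M_0.
\end{equation}
This holds for $g\in\wt M_0U_\alpha$, because the successive conjugates of such $g$ stay in $\wt B$.

The stabilizer of $y_1$ in $\wt L\wt M_0$ lies in $\wt M_0U_\alpha$. So for $f\in\cS$ we can define a section $T'f$ of $\cE$ by
\[(T'f)(g'y_1):=g'\bigl((Tg^{-1}f)(y_1)\bigr)\qquad(g\in\wt L\wt M_0).\]
The map $T'$ satisfies \eqref{eq:braid}. The section $Tf-T'f$ vanishes on $\{y_s\}$ and is fixed by an open subgroup of $\wt L$. Put $\mu(f):=(Tf-T'f)(x_1)$. Since $\wt M_0U_\alpha$ is transitive on $C^\circ$, it suffices to prove $\mu=0$. By \eqref{eq:germ},
\begin{equation}\label{eq:mu}
\mu(a\,n(u)f)=0\quad\text{for all $a\in\wt M_0$ and all $u$ outside a compact set,}
\end{equation}
where the compact set depends only on $f$.

Use the coordinates $(t,u)$ on $C^\circ$. Take $f=k\otimes1_{\mathcal L}$, where $k$ is a compactly supported section over $\{x_t\}$ and $\mathcal L\subset D_0$ is a lattice. Take $a=\beta^\vee(c)$, where $c$ is a square. Then \eqref{eq:mu} says that $\mu$ kills $k\otimes1_{u_0+c^{-1}\mathcal L}$ whenever $cu_0$ is large. These sections span all sections with compact support in $\{t\ne0,\ u\ne0\}$. Hence $\mu=\mu_x+\mu_y$, where $\mu_x$ is supported on $\{x_t\}$ and $\mu_y$ on $\{y_s\}$.

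The functional $\mu_x$ is $U_{-\alpha}$-invariant, and $\mu_y$ is $U_\alpha$-invariant. So for large $u$, \eqref{eq:mu} reads
\[\mu_x(a\,w(u)f)+\mu_y(af)=0.\]
Replace $u$ by some $u'$ of the same norm with $\epsilon(u,u')=-1$. The element $w(u')w(u)^{-1}=w(-u')^{-1}w(-u)$ acts on each $\cE_{x_t}$ by $-1$. So the first term changes sign, and both terms vanish. Taking $a=1$ gives $\mu_y=0$. Choosing $a$ so that $a\,w(u)=\dot s_\alpha$ gives $\mu_x=0$. This proves \eqref{eq:braid}.

Thus $\wt G$ acts on $\cS$. The stabilizer of a vector contains an open subgroup of every conjugate of $\wt B$, so it is open. The representation is irreducible already under $\wt P_\alpha$, because $\cE$ is a line bundle on a single orbit of characters of $A$. Finally $\cF(\cS)=E$, so $\cS$ is minimal by Lemma~\ref{lem:finite}.
\end{proof}

\begin{proof}[Proof of the rest of Theorem~\ref{thm:main}]
Combine Propositions~\ref{prop:8} and~\ref{prop:7} with Proposition~\ref{prop:data}.
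\end{proof}

\end{document}
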